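\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\mathfrak p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Arnold diffusion and escaping orbits without integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An arbitrary Tonelli system $\ell$ on a closed manifold $N$ is coupled to $k\ge2$ free rotators:
$$
L=\ell(x,\dot x,t)+\tfrac12|\dot\theta|^2-V(x,\theta,t),\qquad (x,\theta,t)\in N\times\T^k\times\T .
$$
We prove Mather's escape conjecture for these systems: for a $C^\infty$-generic potential of any size, there is an orbit whose speed tends to infinity. This orbit can follow any prescribed sequence of cohomology classes of $N$. For $k\ge4$, the direction of $\dot\theta$ can also be made dense in the sphere. The subsystem $\ell$ is not assumed nearly integrable, hyperbolic or generic.
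\end{abstract}
\maketitle

\section{Introduction}

Arnold \cite{Ar} found a nearly integrable system in which the actions drift by a quantity of order one, and he expected this instability to be typical. Mather proposed a version of the problem with no small parameter. Call an orbit \emph{escaping} if its speed tends to infinity as $t\to+\infty$.

\medskip
\noindent{\bf Conjecture} (\cite[Section 13]{Ma2}): {\it Let $L$ be a smooth time-periodic Tonelli Lagrangian on a closed manifold of dimension at least two, whose flow remains complete when any potential is added. Then $L-V$ has an escaping orbit for a $C^\infty$-residual set of potentials $V$.}
\medskip

Much is known near integrable systems. Generic diffusion was established for {\it a priori} unstable systems in \cite{CY,Tr}, and for convex {\it a priori} stable systems in \cite{C,KZ,BKZ,CX}. The recent preprint \cite{Gu} treats analytic systems with a generic integrable part. Far from integrability, unbounded energy growth is known when a geodesic flow with a transversal homoclinic orbit is forced by a generic potential \cite{BT,DLS,GT}. Du \cite{Du} obtains generic escape for twist maps in the $C^{1,\alpha}$-topology.

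The genericity results in smooth topologies rely on normally hyperbolic cylinders. Bernard's forcing theory \cite{Be} needs no cylinder, but its non-degeneracy condition has to be checked for uncountably many cohomology classes. In \cite{CY,C} this is done through the regularity of the barrier functions in a parameter, and that regularity comes from the cylinder.

In this paper the drifting subsystem is arbitrary. Its expansion rates may exceed those of the resonance we use, so no cylinder is available, and we know nothing about its Aubry sets. We replace the regularity of barrier functions by a measure estimate involving finitely many classes.

\subsection{Statement of the main result}
Let $\T=\R/\Z$ and let $N$ be a closed connected manifold, possibly a point. Let $\ell\in C^\infty(TN\times\T)$ be positive definite and superlinear in the velocity. To ensure completeness, we assume that its Hamiltonian $H_0$ satisfies
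\begin{equation}\label{growth}
|\partial_tH_0|\le C(1+|H_0|).
\end{equation}
This holds for every autonomous $\ell$ and every time-periodic mechanical system. Put $M=N\times\T^k$ and
$$
L_V=\ell(x,\dot x,t)+\tfrac12|\dot\theta|^2-V(x,\theta,t),\qquad V\in C^\infty(M\times\T).
$$
Cohomology classes are written $\kappa=(c,\omega)\in H^1(N,\R)\times\R^k$.

A set $\cK$ of classes is called \emph{diffusive} if the following holds. For every sequence $(\kappa_i)_{i\in\Z}$ in $\cK$ and all neighborhoods $U_i$ of the Mather sets $\tilde{\mathcal M}(\kappa_i)$, some orbit visits the $U_i$ in this order. Moreover, the orbit can be chosen escaping if $|\kappa_i|\to\infty$ as $i\to+\infty$.

\begin{theo}\label{main}
Let $k\ge2$. For every $\ell$ there is a residual set $\mathfrak R\subset C^\infty(M\times\T)$ with the following property. For each $V\in\mathfrak R$ there are a non-empty set $\Omega\subset S^{k-1}$ and a positive function $s_0$ on $\Omega\times[0,\infty)$ such that
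$$
\{(c,s\omega):\ c\in H^1(N,\R),\ \omega\in\Omega,\ s\ge s_0(\omega,|c|)\}
$$
is diffusive for $L_V$. If $k\ge4$, the set $\Omega$ is dense in $S^{k-1}$.
\end{theo}

\begin{cor}\label{cor}
Mather's conjecture holds for $\ell+\frac12|\dot\theta|^2$ whenever $k\ge2$. In particular, it holds for the product of any closed Riemannian manifold with the standard flat $\T^2$. The escaping orbit can be chosen so that $\dot x$ is unbounded if $H^1(N,\R)\ne0$, and so that $\dot\theta/|\dot\theta|$ is dense in $S^{k-1}$ if $k\ge4$.
\end{cor}

One rotator is enough to destabilize $\ell$ when the coupling lies in an explicit open cone. The coupling may then be arbitrarily weak.

\begin{theo}\label{one}
Let $k=1$. There is an absolute constant $\epsilon_0>0$ such that, for every $\ell$ and a residual set of potentials in the cone
$$
\{V:\ \max|\partial_\theta(V-a\cos2\pi\theta)|<\epsilon_0a\ \text{ for some }a>0\},
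$$
the whole of $H^1(N,\R)\times\{0\}$ is diffusive for $L_V$.
\end{theo}

These results do not settle Mather's conjecture for Lagrangians without the flat factor. Nor do they remove the cusp from the theorem of \cite{C}, since $s_0$ depends on $V$. We use smooth, time-dependent perturbations and give no estimate of the diffusion time.

\subsection{Brief review of Mather theory}
The following applies to $L_V$, and to its lift to a finite cover of $M$ with a further smooth potential added. By \eqref{growth}, the total energy satisfies $|\dot H|\le C'(1+|H|)$, so all these flows are complete.

Choose closed forms $\eta_c$ on $N$ depending linearly on $c$, and put $\eta_\kappa=\eta_c+\langle\omega,d\theta\rangle$. The minimum of $\int(L-\eta_\kappa)d\mu$ over invariant probability measures is $-\alpha(\kappa)$. The measures attaining it are called minimal, and the union of their supports is $\tilde{\mathcal M}(\kappa)$. Put
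$$
\lambda_\kappa=\eta_\kappa-\alpha(\kappa)dt,\qquad A_\kappa(\gamma)=\int_\gamma (L\,dt-\lambda_\kappa).
$$
A \emph{$\kappa$-minimizer} minimizes $A_\kappa$ with fixed endpoints on each compact time interval. For points $z,z'$ of configuration space-time, $h_\kappa(z,z')$ is the least action from $z$ to $z'$. Writing $z'+n$ for translation in time by $n\in\Z$, set
$$
h^\infty_\kappa(z,z')=\liminf_{n\to\infty}h_\kappa(z,z'+n).
$$
We use the following standard facts \cite{Ma1,Ma2,Be}.

\begin{enumerate}
\item[(F1)] Minimizers on intervals of length at least $1$ are orbits. Their speed is bounded uniformly when $\kappa$ and the $C^1$-norm of the potential are bounded. For durations at least $2$, the function $h_\kappa$ is bounded and Lipschitz.
\item[(F2)] The function $h_\kappa^\infty$ satisfies the triangle inequality, and $h_\kappa^\infty(z,z)\ge0$. If $h^\infty_\kappa(z,z)=0$, a minimizer defined on $\R$ passes through $z$. The Mather set consists of minimizers defined on $\R$, and it is a graph over a subset of $\{h^\infty_\kappa(z,z)=0\}$.
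\item[(F3)] When the class and the potential converge, limits of minimal measures are minimal. So are limits of time averages along minimizers whose durations tend to infinity.
\item[(F4)] Suppose that the minimal measure is unique, and let $o$ be a point of its projected support. Then $u^-=h^\infty_\kappa(o,\cdot)$ and $u^+=-h^\infty_\kappa(\cdot,o)$ are, up to constants, the only backward and forward weak KAM solutions, and
$$
h^\infty_\kappa(z,z')=u^-(z')-u^+(z).
$$
Weak KAM solutions are equi-Lipschitz and stable under uniform limits. Hence, modulo constants, $u^\pm$ depend continuously on the potential among those potentials for which the minimal measure is unique.
\end{enumerate}

\subsection{Outline of the proof}
When the rotators move fast along a resonance $\langle j,\omega\rangle=0$, a weak term $a\cos2\pi\langle j,\theta\rangle$ makes the resonant angle of a minimizer behave like a pendulum, whatever the other coordinates do. We prove this in Section 2. Each turn of the pendulum crosses a fixed section once.

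In Section 3 we divide a segment of classes into $n$ steps. A step can be made during one turn if a certain barrier function has a localized minimum of depth $C/n$. We show that this fails for a set of parameters of measure $O(n^{-2})$. So all $n$ steps succeed for most parameters, and the classes in between never have to be examined. Section 4 turns the steps into an orbit. The construction follows the variational scheme of \cite{Ma2,Bs}, with the class changed across a hypersurface as in \cite[Section 6]{C}.

In Section 5 we cross each strong resonance by means of a second pendulum orthogonal to it, so that the dynamics at that resonance need not be analyzed. Auxiliary resonances of high order are used in \cite{CX}, and \cite{Gu} chooses new resonances weakly coupled to the old ones.

\section{Dynamics along a fast resonance}

Let $j\in\Z^k$ be primitive. Put $\varphi=\langle j,\theta\rangle$, $q=3|j|^2$ and
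$$
\Gamma=\{m\in\Z^k:\langle j,m\rangle\in q\Z\},\qquad M_j=N\times\R^k/\Gamma .
$$
On this $q$-fold cover of $M$, the angle $\varphi$ takes values in $\R/q\Z$, and $|\varphi|$ denotes its distance to $0$. Fix a smooth even function $\Pi_j\ge0$ on $\R/q\Z$ that vanishes exactly where $|\varphi|\le2/3$. A \emph{pendulum} is a pair $\p=(j,a)$ with $a>0$ rational. It determines the Lagrangian
$$
L^\p_V=L_V+a\Pi_j(\varphi)\qquad\text{on }M_j .
$$
The added term singles out one well of the pendulum. It vanishes near all the orbits we construct.

\begin{defi}
Let $\cO$ be a set of potentials and $\cK$ a set of classes. We say that $\p$ \emph{traps} $\cO\times\cK$ if there are $\sigma>0$ and $T\ge2$ such that, for all $V\in\cO$ and $\kappa\in\cK$:
\begin{enumerate}
\item[(T1)] every $\kappa$-minimizer of $L_V^\p$ defined on $\R$ satisfies $|\varphi|<1/4$;
\item[(T2)] if a $\kappa$-minimizer of $L^\p_V$ has duration at least $T$ and $|\varphi|\le1/2$ at both ends, then wherever $|\varphi|\ge1/4$ one has $\frac d{dt}|\varphi|\le-\sigma$ in the first half of the time interval, and $\frac d{dt}|\varphi|\ge\sigma$ in the second half.
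\end{enumerate}
It traps \emph{strictly} if, in addition,
\begin{enumerate}
\item[(T3)] every $\kappa$-minimizer of $L_V$ on $M$ defined on $\R$ satisfies $\dist(\varphi,\Z)<1/4$.
\end{enumerate}
\end{defi}

A minimizer as in (T2) has $|\varphi|\ge1/4$ only on an initial and a terminal interval, and $|\varphi|\le1/2$ throughout. It therefore projects to an orbit of $L_V$.

\begin{lem}\label{apriori}
Fix $\p$ and a $C^1$-bounded set of potentials. Consider $(c,\omega)$-minimizers of $L_V$ or $L^\p_V$ on a time interval of length $1$. Uniformly in $V$ and $\omega$:
\begin{enumerate}
\item[(a)] $|\dot\theta-\omega|\le\Lambda$, where $\Lambda$ is independent of $c$;
\item[(b)] $\int|\dot x|dt$ is bounded when $|c|$ is bounded;
\item[(c)] $\max|\dot x|\to\infty$ as $|c|\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Keep $x$, and replace $\theta-\omega t$ by a shortest segment with the same ends. This bounds $\int|\dot\theta-\omega|^2dt$. Since $\ddot\theta$ is bounded, (a) follows. For (b), keep $\theta$, replace $x$ by a shortest geodesic, and use superlinearity.

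For (c), suppose that $|\dot x|\le R$, so that $\int_x\eta_c\le CR|c|$. Fix finitely many loops whose classes span $H_1(N,\R)$. Run through one of them, in the right direction, a number of times depending only on $R$. This gives a competitor with the same ends, with speed bounded in terms of $R$, and with $\int\eta_c\ge(CR+1)|c|$. Minimality then bounds $|c|$ in terms of $R$.
\end{proof}

The next lemma concerns the rotators alone. In it, $(q,Q)$ is either
$$
\bigl(1,\ a(1-\cos2\pi\varphi)\bigr)\qquad\text{or}\qquad\bigl(3|j|^2,\ a(1-\cos2\pi\varphi+\Pi_j)\bigr).
$$
In both cases $Q\ge0$ vanishes only at $0\in\R/q\Z$.

\begin{lem}\label{rotator}
Let $X$ be a flat torus, let $\varphi:X\to\R/q\Z$ be a surjective homomorphism with connected kernel, and let $K>0$. There are $\epsilon,\sigma,T>0$ with the following property. Let $U(\vartheta,t)$ be a $C^1$-function with $|\partial_\vartheta U|\le K$ and
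\begin{equation}\label{average}
\Bigl|\int_J\bigl(U(\vartheta,t)-U(0,t)-Q(\varphi(\vartheta))\bigr)dt\Bigr|\le\epsilon
\end{equation}
for all $\vartheta\in X$ and all intervals $J$ of length at most $1$. Then the minimizers of $\int(\frac12|\dot\vartheta|^2+U)dt$ on $X$ have the property in {\rm(T1)}. If $q>1$, they also have the property in {\rm(T2)}.
\end{lem}

\begin{proof}
Minimizers satisfy $|\ddot\vartheta|\le K$, and their speed is bounded as in Lemma \ref{apriori}(a). Suppose that the assertion fails along a sequence with $\epsilon,\sigma\to0$ and $T\to\infty$. By time reversal, we may assume that a failure of (T2) occurs in the first half of the interval. After translating time and passing to a subsequence, we obtain a $C^1_{\rm loc}$-limit $\vartheta$ of one of two kinds:
\begin{enumerate}
\item[(i)] it is defined on $\R$, and $|\varphi|\ge1/4$ at some time;
\item[(ii)] $q>1$, it is defined on $[0,\infty)$, it starts with $|\varphi|\le1/2$, and at some time $|\varphi|\ge1/4$ while $|\varphi|$ does not have negative derivative.
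\end{enumerate}

For curves $\zeta$ with a given Lipschitz constant on a bounded interval, freeze $\zeta$ on subintervals of length $\sqrt\epsilon$. Then \eqref{average} gives
$$
\int\bigl(U(\zeta,t)-U(0,t)\bigr)dt=\int Q(\varphi(\zeta))dt+O(\sqrt\epsilon).
$$
Hence $\vartheta$ is a minimizer for the autonomous Lagrangian $\frac12|\dot\vartheta|^2+Q(\varphi)$.

Comparison with curves that wait in $\ker\varphi$ shows that its total action is finite. The energy and the velocity component along $\ker\varphi$ are conserved, so both vanish. Thus $\varphi$ is either identically $0$, or moves with non-zero speed and tends to $0\in\R/q\Z$ at each infinite end.

Since $\ker\varphi$ is connected, any two of its points can be joined in a long time with arbitrarily small action. In case (i), the total action is therefore zero and $\varphi\equiv0$, a contradiction. In case (ii), the angle $\varphi$ must go to $0$ along the arc on which $\int\sqrt Q\,|d\varphi|$ is least. This is the arc inside $[-1/2,1/2]$, and along it $\frac d{dt}|\varphi|<0$. This is again a contradiction.
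\end{proof}

By a \emph{polynomial with spectrum} $\cS$ we mean a real function
$$
P=\sum_{m\in\cS}P_m(x,t)e^{2\pi i\langle m,\theta\rangle},
$$
where $\cS\subset\Z^k$ is finite and the coefficients are smooth, possibly zero. Polynomials are dense in $C^\infty(M\times\T)$. For $Y\subset\R^k$, let $\cS_Y$ be the set of $m\in\cS$ such that $\langle m,\omega\rangle=0$ for some $\omega\in Y$.

\begin{pro}\label{trap}
Let $P$ have spectrum $\cS$, and let $\p=(j,a)$, where $j$ is parallel to no non-zero element of $\cS$. Then $P+a\cos2\pi\varphi$ has an open neighborhood $\cO$ with the following property.

Let $Y\subset j^\perp\setminus\{0\}$ be compact and convex with $\cS_Y\perp j$, and let $R\ge1$. Then there is $s_*>0$ such that $\p$ traps $\cO\times\cK(Y,R)$, where
$$
\cK(Y,R)=\{(c,s\omega):\ |c|\le R,\ \omega\in Y,\ s\ge s_*\}.
$$
The trapping is strict if some $e\in\Z^k$ satisfies $\langle j,e\rangle=1$ and $e\perp\cS_Y$.
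\end{pro}

\begin{proof}
For (T1) and (T2), take $E=\R j$ and $X=E/(E\cap\Gamma)=\R j/3\Z j$. Then $\varphi:X\to\R/q\Z$ is an isomorphism. For (T3), take $E=\cS_Y^\perp$ and $X=E/(E\cap\Z^k)$. The kernel of $\varphi:X\to\R/\Z$ is connected because $e\in E$. In both cases $j\in E$ and $\cS_Y\perp E$.

Given a $(c,s\omega)$-minimizer, lift $\theta$ to $\R^k$ and write $\theta=\vartheta+\psi$, where $\vartheta$ is the orthogonal projection of $\theta-s\omega t$ to $E$. Then $\langle j,\psi\rangle=0$, $|\dot\psi-s\omega|\le\Lambda$, and
$$
|\dot\theta-s\omega|^2=|\dot\vartheta|^2+|\dot\psi-s\omega|^2 .
$$
Keeping $x$ and $\psi$ fixed, we see that $\vartheta$ is a minimizer on $X$ for
$$
U(\vartheta,t)=a\Pi_j(\varphi(\vartheta))-V(x(t),\vartheta+\psi(t),t).
$$
For (T3) the term $a\Pi_j$ is omitted.

Write $V=P+a\cos2\pi\varphi+V'$ with $\|V'\|_{C^1}<1$. This fixes $K$. Only finitely many subspaces $E$ occur, so one $\epsilon$ in Lemma \ref{rotator} serves for all $Y$. Define $\cO$ by $\|V'\|_{C^1}<\min(1,\epsilon/4)$.

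It remains to check \eqref{average}. The contribution of $V'$ is at most $\epsilon/2$. Harmonics of $P$ with $m\perp E$ cancel in $U(\vartheta,t)-U(0,t)$. Every other harmonic has $m\notin\cS_Y$, so $|\langle m,\omega\rangle|$ has a positive lower bound on $Y$. It contributes integrals
$$
\int_Jf(t)e^{2\pi is\langle m,\omega\rangle t}dt,\qquad f(t)=P_m(x(t),t)e^{2\pi i\langle m,\vartheta+\psi(t)-s\omega t\rangle}.
$$
By Lemma \ref{apriori}, $f$ and its total variation on $J$ are bounded in terms of $R$, independently of $s$. Integration by parts shows that these integrals are $O(1/s)$. So \eqref{average} holds for large $s$.
\end{proof}

The set $\cK(Y,R)$ is convex. By Lemma \ref{apriori}(a), we may and do enlarge $s_*$ so that its minimizers of duration at least $1$ satisfy
\begin{equation}\label{fast}
|\dot\theta|\ge\tfrac12|s\omega| .
\end{equation}

\section{Barrier functions and local connections}

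Given $V$, a \emph{node} is a pair $\nu=(\p,\kappa)$ such that $\p$ traps $\{V\}\times\{\kappa\}$ and $L^\p_V$ has a unique $\kappa$-minimal measure $\mu_\nu$. We write $u^\pm_\nu$ for the functions in (F4). The first lemma is Ma\~n\'e's argument for generic uniqueness \cite{Me}.

\begin{lem}\label{unique}
There is a residual set $\mathfrak G$ such that, for $V\in\mathfrak G$, every trapped pair $(\p,\kappa)$ with $\kappa$ rational is a node.
\end{lem}

\begin{proof}
Fix $\p$, $\kappa$ and $f\in C^\infty(M\times\T)$. The value $\alpha(\kappa)$ for $L^\p_{V+\tau f}$ is convex in $\tau$, and $\int f\,d\mu$ is a subgradient for each minimal measure $\mu$. So the set of $V$ for which these integrals vary by less than $1/n$ is dense. It is open by (F3).

Intersect these sets over $n$, $\p$, rational $\kappa$ and a countable dense set of $f$. For $V$ in the intersection, all minimal measures have the same projection to $M\times\T$. By (T1), they have the same projection to $M_j\times\T$. By the graph property, they coincide.
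\end{proof}

\subsection{Gates}
We connect nodes by two kinds of gates. Each consists of a compact set $G$, a barrier function $B$ and a smooth function $g$ such that
\begin{equation}\label{gate}
\min_G(B+g)<\min_{\partial G}(B+g).
\end{equation}

\smallskip\noindent{\bf Crossing gates.}
Let $\nu=(\p,\kappa)$ and $\nu'=(\p,\kappa')$. Put
$$
\Sigma=\{\varphi\equiv\tfrac12\ \mathrm{mod}\ 1\}\subset M\times\T .
$$
Each $z\in\Sigma$ has one lift $z^{\rm in}$ with $\varphi=1/2$ and one lift $z^{\rm out}$ with $\varphi=-1/2$. Define
\begin{equation}\label{barrier}
B(z)=u^-_\nu(z^{\rm in})-u^+_{\nu'}(z^{\rm out}).
\end{equation}
A crossing gate from $\nu$ to $\nu'$ is a compact subset $G$ of an open coordinate ball $D\subset\Sigma$ for which \eqref{gate} holds. Here $g$ is a primitive of $\lambda_\kappa-\lambda_{\kappa'}$ on $D$, and $\partial G$ is taken in $\Sigma$. Note that the two terms in \eqref{barrier} belong to different classes.

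\smallskip\noindent{\bf Switching gates.}
Let $\nu=(\p,\kappa)$ and $\nu'=(\p',\kappa)$ be strictly trapped nodes, with angles $\varphi$ and $\varphi'$. Take $g=0$ and
$$
G=\{\dist(\varphi,\Z)\le\tfrac13,\ \dist(\varphi',\Z)\le\tfrac13\}\subset M\times\{0\},
$$
with boundary taken in $M\times\{0\}$. Let $z^{\rm in}$ and $z^{\rm out}$ be the lifts to the two covers with $|\varphi|\le1/3$ and $|\varphi'|\le1/3$ respectively. Define $B$ by \eqref{barrier}.

\begin{lem}\label{switch}
At a strictly trapped node, $\mu_\nu$ projects to the unique $\kappa$-minimal measure of $L_V$. Every switching gate satisfies \eqref{gate}.
\end{lem}

\begin{proof}
By (T1) and (T3), a minimal measure of either $L_V$ or $L^\p_V$ gives an invariant measure of the other with the same action. So the values $\alpha(\kappa)$ agree and the minimal measures correspond.

Choose the same point $o$ at time $0$ for both nodes; another choice changes $B$ only by a constant. Then $o\in G$ and $B(o)=0$. Let $h^\infty_\kappa$ refer to $L_V$. Since the added terms are non-negative, for $z\in\partial G$ we have
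$$
B(z)\ge h^\infty_\kappa(o,z)+h^\infty_\kappa(z,o)\ge h^\infty_\kappa(z,z)>0 .
$$
The last inequality follows from (F2) and (T3).
\end{proof}

We say that $\nu$ is \emph{linked} to $\nu'$ if a finite sequence of nodes and gates leads from $\nu$ to $\nu'$.

\subsection{Genericity of crossing gates}
The next proposition is the main step. Like \cite{BC}, it uses the dependence of minimal actions on the potential. Its quantitative form resembles the isolation lemma of \cite{MVV}.

\begin{pro}\label{generic}
Let $\cO$ be open, let $\cK$ be convex, and suppose that $\p$ traps $\cO\times\cK$. For a residual set of $V\in\cO$, the node $(\p,\kappa)$ is linked to $(\p,\kappa')$ for all rational $\kappa,\kappa'\in\cK$.
\end{pro}

\begin{proof}
It suffices to treat one pair $\kappa,\kappa'$. Fix $V\in\cO\cap\mathfrak G$ and a $C^1$-bounded open neighborhood $\cO_1\subset\cO$ of $V$. The constants below are uniform for potentials in $\cO_1$ and classes in $[\kappa,\kappa']$.

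\smallskip\noindent\emph{Step 1: the family of potentials.}
Put $\kappa_i=\kappa+\frac in(\kappa'-\kappa)$ for $0\le i\le n$. Let $d$ be a Riemannian distance on $M\times\T$. Since $\Sigma$ is compact and $\alpha$ is Lipschitz on the segment, there are $r,C_1>0$, independent of $n$, with the following property. Each set $\{z'\in\Sigma:d(z,z')\le2r\}$, $z\in\Sigma$, lies in a coordinate ball on which the primitives of $\lambda_{\kappa_{i-1}}-\lambda_{\kappa_i}$ oscillate by at most
$$
\Delta=C_1/n .
$$

Let $\Sigma_\delta=\{\dist(\varphi-\frac12,\Z)<\delta\}$ with $\delta<1/4$. A minimizer as in (T2) meets $\Sigma_\delta$ only on an initial and a terminal interval, each of length at most $\delta/\sigma$. By (F1), we can fix $\delta$ so that these pieces lie within $r/4$ of the corresponding endpoints.

Choose smooth functions $W_1,\dots,W_b\ge0$ on $M\times\T$, with supports in $\Sigma_\delta$ of diameter less than $r/4$, such that the sets $\{W_l>1\}$ cover $\Sigma$. By compactness and the bound on speeds, there is $\beta>0$ with the following property. Each $z\in\Sigma$ has an index $l(z)$ such that $W_{l(z)}(z)>1$ and $\int W_{l(z)}dt\ge\beta$ along every such minimizer ending at $z$. Put
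$$
V_\xi=V-\sum_l\xi_lW_l,\qquad \xi\in[0,\epsilon]^b,
$$
with $\epsilon>0$ so small that all $V_\xi$ lie in $\cO_1$. This family does not depend on $n$.

By (T1), the minimal measures for $V$ and for $V_\xi$ lie in an open set on which all $W_l$ vanish. Hence $\alpha(\kappa_i)$ and the unique $\kappa_i$-minimal measure do not depend on $\xi$. So each $(\p,\kappa_i)$ is a node for every $V_\xi$, and we can fix its point $o_i$.

\smallskip\noindent\emph{Step 2: failure of a gate gives an inequality.}
Fix $i$. Let $B_\xi$ be the barrier \eqref{barrier} from $\kappa_{i-1}$ to $\kappa_i$, and put $m(\xi)=\min_\Sigma B_\xi$.

Given $\xi$ and $z\in\Sigma$, take sequences of minimizers from $o_{i-1}$ to $z^{\rm in}$ and from $z^{\rm out}$ to $o_i$ that realize the two lower limits in $B_\xi(z)$. Along a subsequence, the integral of $W_l$ over both curves converges to a number $w_l(z)$. These numbers are uniformly bounded, and $w_l(z)=0$ unless the support of $W_l$ comes within $r/4$ of $z$. Using the same curves for another parameter $\xi'$ gives
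\begin{equation}\label{super}
B_{\xi'}(z)\le B_\xi(z)+\sum_lw_l(z)(\xi'_l-\xi_l).
\end{equation}
In particular, $m$ is Lipschitz.

Let $z_0$ minimize $B_\xi$, and let $\mathcal C$ be its connected component in the compact set
$$
X_\xi=\{z\in\Sigma:B_\xi(z)\le m(\xi)+\Delta\}.
$$
Suppose first that $\mathcal C$ lies in the open $2r$-ball about $z_0$. Then this ball contains a relatively open and closed subset of $X_\xi$ containing $\mathcal C$. A small compact neighborhood $G$ of that subset satisfies $\partial G\cap X_\xi=\varnothing$. Thus $B_\xi>m(\xi)+\Delta$ on $\partial G$, and $G$ is a crossing gate.

Consequently, if there is no gate, $\mathcal C$ contains points $z_1,z_2$ at distances $r$ and $2r$ from $z_0$. The three points are at mutual distance at least $r$. Put $l_1=l(z_1)$ and $l_2=l(z_2)$, so that $l_1\ne l_2$. At $z_0,z_1,z_2$ the vector $(w_{l_1},w_{l_2})$ has the respective forms
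$$
(0,0),\qquad(\beta_1,0),\qquad(0,\beta_2),\qquad\text{with }\beta_1,\beta_2\ge\beta .
$$
Let $\xi'\in[0,\epsilon]^b$ differ from $\xi$ only in these two coordinates, by $v_1$ and $v_2$. Applying \eqref{super} at the three points, we obtain
\begin{equation}\label{corner}
m(\xi')-m(\xi)\le\Delta+\beta\min(0,v_1,v_2).
\end{equation}

\smallskip\noindent\emph{Step 3: the measure estimate.}
For fixed $l_1\ne l_2$, consider the closed set of $\xi$ for which \eqref{corner} holds for all such $\xi'$. Suppose that $\xi$ and $\xi'$ both belong to it and differ only in these two coordinates. Adding the two inequalities gives
$$
0\le2\Delta+\beta\min(0,v_1,v_2)+\beta\min(0,-v_1,-v_2)\le2\Delta-\beta\max(|v_1|,|v_2|).
$$
So each section of this set by an $(l_1,l_2)$-plane lies in a square of side $2\Delta/\beta$. By Fubini's theorem, the set has measure at most $(2\Delta/\beta)^2\epsilon^{b-2}$.

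Now sum over $i$, $l_1$ and $l_2$. Outside a set of measure at most
$$
n\,b^2\Bigl(\frac{2C_1}{n\beta}\Bigr)^2\epsilon^{b-2},
$$
all $n$ gates exist. For large $n$ this number is less than $\epsilon^b$, so some $V_\xi$ has all $n$ gates.

By (F4), the finitely many strict inequalities \eqref{gate} persist for all potentials in $\mathfrak G$ close to $V_\xi$. Hence the desired set contains the intersection of $\mathfrak G$ with an open dense subset of $\cO$.
\end{proof}

\section{Variational construction of global connecting orbits}

\begin{theo}\label{orbit}
Let $\nu_i=(\p_i,\kappa_i)$, $i\in\Z$, be nodes, with a gate $G_i$ from $\nu_{i-1}$ to $\nu_i$ for each $i$. Let $U_i\subset TM\times\T$ be open sets of positive measure for the projections of $\mu_{\nu_i}$. Then there are an orbit of $L_V$ and times $t_i$, with $t_{i+1}\ge t_i+1$, such that on $[t_i,t_{i+1}]$ the orbit meets $U_i$ and lifts to a $\kappa_i$-minimizer of $L_V^{\p_i}$.
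\end{theo}

\begin{proof}
Let $B_i,g_i$ be the functions of the gate $G_i$, and let $d_i>0$ be the difference of the two sides of \eqref{gate}. On each $G_i$, choose a continuous lift of the time coordinate to $\R$. For integers $T_i\le T_i'$, put
$$
F_i(z,z')=\min_{T_i\le n\le T_i'}h_{\kappa_i}(z^{\rm out},z'^{\,\rm in}+n),\qquad z\in G_i,\ z'\in G_{i+1},
$$
where the action is that of $L^{\p_i}_V$. By equicontinuity, compactness and (F4), we can choose first $T_i$ and then $T_i'$ so that
\begin{equation}\label{split}
\bigl|F_i(z,z')-u^-_{\nu_i}(z'^{\,\rm in})+u^+_{\nu_i}(z^{\rm out})\bigr|<\tfrac14\min(d_i,d_{i+1}).
\end{equation}
We take $T_i$ so large that (T2) applies to the minimizers involved and that, by (F3), each of them meets $U_i$.

Fix $I\ge1$ and points $z_{\pm I}\in G_{\pm I}$. Minimize the continuous function
$$
\sum_{-I\le i<I}F_i(z_i,z_{i+1})+\sum_{|i|<I}g_i(z_i)
$$
over $z_i\in G_i$, $|i|<I$. If some $z_i$ lay on $\partial G_i$, then by \eqref{split} we would lower the sum by moving it to a minimum point of $B_i+g_i$. So every $z_i$ is an interior point. By (T2), the minimizers that realize the $F_i$ project to orbits of $L_V$. After integer translations in time they form a continuous curve. We show that it has no corners.

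Let $p^\mp$ and $H^\mp$ be the momentum and the energy just before and just after $z_i$. Move $z_i$ inside the gate and deform the two adjacent arcs smoothly. The variation of $g_i$ cancels the variation of the integrals of $\lambda_{\kappa_{i-1}}$ and $\lambda_{\kappa_i}$. By the first variation formula, the covector $(p^--p^+,\ H^+-H^-)$ vanishes on the tangent space of the gate.

At a switching gate this says that $p^-=p^+$. At a crossing gate it says that the $N$-components of the momenta agree, that $\dot\theta^+-\dot\theta^-=\tau j$ for some $\tau\in\R$, and that $H^+=H^-$. Therefore
$$
0=|\dot\theta^+|^2-|\dot\theta^-|^2=\tau(\dot\varphi^++\dot\varphi^-).
$$
By (T2), both $\dot\varphi^\pm$ are positive, so $\tau=0$. Thus the curve is an orbit.

Normalize time so that $t_0$ is the chosen time coordinate of $z_0$. For each $i$, the duration and the speed of the $i$-th arc are bounded independently of $I$. A diagonal limit as $I\to\infty$ gives the required orbit. Its arcs are minimizers of the same kind, so they still meet the $U_i$.
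\end{proof}

\section{Proof of the main theorems}

\subsection{One rotator}
We first prove Theorem \ref{one}. Take $j=1$. For rational $a>0$, let $\cO_a$ be the open set of potentials satisfying the inequality in the theorem with this $a$. The cone is the union of these sets.

For a $(c,0)$-minimizer, keep $x(t)$ fixed. Then $\theta$ minimizes the action with $U=a\Pi_1-V$ on $\R/3\Z$, or with $U=-V$ on $\T$. In the time $\sqrt a\,t$, the function $U$ is replaced by $U/a$. If $\epsilon_0$ is a small absolute constant, $U/a$ satisfies the hypotheses of Lemma \ref{rotator} with amplitude $1$. Hence $(1,a)$ strictly traps $\cO_a\times(H^1(N,\R)\times\{0\})$.

Take $V\in\cO_a$ generic in the sense of Lemma \ref{unique} and Proposition \ref{generic}. Let classes $\kappa_i$ and open neighborhoods $U_i$ of their Mather sets be given. By (F3) and Lemma \ref{switch}, there are rational classes $\kappa_i'$, arbitrarily close to $\kappa_i$, whose minimal measures give positive mass to $U_i$. Link $\kappa_i'$ to $\kappa'_{i+1}$ and apply Theorem \ref{orbit}, with no condition on visits at the intermediate nodes.

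Suppose now that $|\kappa_i|\to\infty$. If $\dim H^1(N,\R)\ge2$, we link along polygonal lines that leave every compact set. If the dimension is $1$ and the $\kappa_i$ eventually have one sign, segments do the same. By Lemma \ref{apriori}(c), the maximal speed on unit time intervals then tends to infinity. Since $|\dot H|\le C'(1+|H|)$, the orbit escapes.

The remaining case is that of dimension $1$ with infinitely many changes of sign. There the links pass through $c=0$, and the argument gives the prescribed visits and unbounded speed only. \emph{In Theorem \ref{one} with $\dim H^1(N,\R)=1$, the escape clause is therefore asserted only for $c_i\to+\infty$ or $c_i\to-\infty$.} No such restriction arises in Theorem \ref{main}. \hfill$\Box$

\subsection{Choice of the resonances}

\begin{lem}\label{lattice}
Let $j\in\Z^k$ be primitive, let $F\subset j^\perp$ be a rational subspace of dimension at least $2$, and let $\cS\subset\Z^k$ be finite. Then the primitive vectors $j'\in F$ with the following two properties have dense directions in $F$:
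\begin{enumerate}
\item[(i)] some $e\in\Z^k$ satisfies $\langle j',e\rangle=1$ and $\langle j,e\rangle=0$;
\item[(ii)] $\cS_{\{\omega\}}\subset F^\perp$ for a dense set of rational $\omega\in F\cap j'^\perp$.
\end{enumerate}
Such a vector $j'$ is parallel to no non-zero element of $\cS$.
\end{lem}

\begin{proof}
Property (i) holds if $j$ and $j'$ are linearly independent modulo every prime $p$. For primitive $j'\perp j$, this is automatic unless $p$ divides $|j|^2$.

Modulo each prime, the lattice $F\cap\Z^k$ spans a space of dimension at least $2$. By the Chinese remainder theorem, it contains a vector $u$ that is independent of $j$ modulo all primes dividing $|j|^2$. The vectors $u+|j|^2v$, $v\in F\cap\Z^k$, have the same property and dense directions. Dividing by the greatest common divisor of the entries preserves both facts. This gives (i).

A vector $m\notin F^\perp$ is orthogonal to all of $F\cap j'^\perp$ only if its projection to $F$ is parallel to $j'$. So (ii) excludes only finitely many directions. The last assertion follows from (ii).
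\end{proof}

Let $k\ge2$. Take any polynomial $P_0$, a primitive vector $j_0$ parallel to no non-zero element of its spectrum, and a rational $a_0>0$. Choose a closed ball $Y_0$ of the hyperplane $j_0^\perp$, not containing $0$, on which no non-zero element of the spectrum is resonant. By Proposition \ref{trap}, $P_0+a_0\cos2\pi\langle j_0,\theta\rangle$ has an open neighborhood $\cO_0$ such that $\p_0=(j_0,a_0)$ strictly traps $\cO_0\times\cK(Y_0,R)$ for every $R$.

Since $a_0$ can be arbitrarily small, countably many such sets $\cO_0$ have dense union. It is therefore enough to prove Theorem \ref{main} for a residual subset of one of them.

A \emph{route} over an open set $\cO\subset\cO_0$ is a finite sequence $(\p_i,Y_i)$, starting with $(\p_0,Y_0)$, with the following properties.
\begin{itemize}
\item The set $Y_i\subset j_i^\perp\setminus\{0\}$ is compact and convex. For every $R$, the pendulum $\p_i$ traps $\cO\times\cK(Y_i,R)$, and \eqref{fast} holds there.
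\item Consecutive sets $Y_i$ share a rational point $\omega$. If their pendula differ, both strictly trap $\cO\times\cK(\{\omega\},1)$.
\item The last set $Y_i$ is a ball of its hyperplane, and it is trapped strictly.
\end{itemize}

\begin{pro}\label{route}
Let $k\ge4$, and let $\mathcal V\subset\R^k\setminus\{0\}$ be a non-empty open cone. Every non-empty open set $\cO'\subset\cO_0$ contains a non-empty open set over which there is a route whose last ball lies in $\mathcal V$.
\end{pro}

\begin{proof}
Choose a polynomial $P\in\cO'$, and a spectrum $\cS$ for it that contains $j_0$.

\smallskip\noindent\emph{Step 1: a hyperplane meeting $Y_0$ and $\mathcal V$.}
Since $k\ge4$, some non-zero vector is orthogonal to $j_0$, to the center of $Y_0$ and to a point of $\mathcal V$. If the direction of $j\in j_0^\perp$ is close to this vector, then $j^\perp$ meets both $\mathcal V$ and the relative interior of $Y_0$. Choose such a $j$ by Lemma \ref{lattice}, applied to $j_0$ and $F=j_0^\perp$.

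Take $a$ so small that $P+a\cos2\pi\langle j,\theta\rangle\in\cO'$, and apply Proposition \ref{trap} to $\p=(j,a)$. By (ii), there is a rational $\omega_0\in Y_0\cap j^\perp$ at which the only resonant elements of $\cS$ are multiples of $j_0$. By (i), $\p$ traps strictly at $\omega_0$.

The walls $m^\perp\cap j^\perp$, $m\in\cS\setminus\{0\}$, divide $j^\perp$ into finitely many open convex chambers. The pendulum $\p$ traps strictly on compact convex subsets of a chamber. It also traps on a short segment from $\omega_0$ into an adjacent chamber, because $j_0\perp j$. Choose a finite sequence of chambers from this one to a chamber meeting $\mathcal V$, such that consecutive chambers have a common facet. It remains to cross these facets.

\smallskip\noindent\emph{Step 2: crossing a facet.}
Let the facet be a relatively open subset of $F=\{j,m\}^\perp$. This space has dimension $k-2\ge2$. Let $P'$ be the polynomial constructed so far, with spectrum $\cS'\supset\cS$. The condition that $j'^\perp$ meet the facet holds for a non-empty open set of directions $j'\in F$. Choose such a $j'$ by Lemma \ref{lattice}, applied to $j$, $F$ and $\cS'$. Then choose a rational point $\omega\in j'^\perp$ of the facet, $\omega\neq0$, with
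$$
\cS'_{\{\omega\}}\subset F^\perp=\operatorname{span}(j,m).
$$

Let $\bar m$ be the orthogonal projection of $m$ to $j^\perp$. For small rational $\tau>0$, put
$$
Y=[\omega-\tau\bar m,\ \omega+\tau\bar m]\subset j^\perp\cap j'^\perp .
$$
The endpoints of $Y$ lie in the two chambers adjacent to the facet. We still have $\cS'_Y\subset\operatorname{span}(j,m)$, so $\cS'_Y\perp j'$. At an endpoint, a resonant element of $\cS'$ must also be orthogonal to $\bar m$, so it is a multiple of $j$.

Apply Proposition \ref{trap} to $P'$ and $\p'=(j',a')$. This pendulum traps on $Y$, and by (i) it traps strictly at the endpoints, where $\p$ does too. We choose $a'$ so small that $P'+a'\cos2\pi\langle j',\theta\rangle$ lies in $\cO'$ and in all the neighborhoods obtained earlier.

Treat the facets one after another. Inside each chamber, join the endpoints by a segment. In the last chamber, finish with a segment to a rational point of a ball contained in both $\mathcal V$ and that chamber. This gives a route over the intersection of $\cO'$ with the finitely many neighborhoods. That intersection is open and contains the last polynomial.
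\end{proof}

\subsection{Proof of Theorem \ref{main}}
If $k\ge4$, take a countable base of open cones. For each cone, Proposition \ref{route} gives countably many open sets with routes, whose union is dense in $\cO_0$. If $k=2$ or $3$, use only the one-term route $(\p_0,Y_0)$. Apply Proposition \ref{generic} to all terms of all these routes and all integers $R\ge1$.

We obtain a residual set of $V\in\cO_0\cap\mathfrak G$ with two properties. First, any two rational classes in the same set $\cK(Y_i,R)$ of a route available at $V$ are linked. Second, if $k\ge4$, a route to each cone of the base is available at $V$.

Let $\Omega$ consist of the directions of $Y_0$ and of the last balls of the available routes. It is dense if $k\ge4$. For $\omega\in\Omega$, fix one such ball $Y$ meeting the ray of $\omega$. Choose $s_0(\omega,|c|)\ge|c|$ so large that, for $s\ge s_0$, the class $(c,s\omega)$ lies in $\cK(Y,R)$ with $R=\lceil|c|\rceil+1$.

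Let $\kappa_i=(c_i,s_i\omega_i)$ be a sequence of such classes, and let $U_i$ be open neighborhoods of their Mather sets. Rational classes are dense in $\cK(Y,R)$. So by (F3) and Lemma \ref{switch}, we can replace $\kappa_i$ by a rational class of the same set, at distance less than $1$, whose measure $\mu_\nu$ gives positive mass to $U_i$.

We link consecutive classes in five stages.
\begin{enumerate}
\item Multiply the rotator component by a large rational factor.
\item Move $c$ to $0$.
\item Follow the first route back to $Y_0$ and then the second route forward, with all $Y_i$ scaled by one large rational $s$. Where the pendulum changes, use Lemma \ref{switch}.
\item Move $c$ to its new value.
\item Descend radially to the new class.
\end{enumerate}
The links constructed in Proposition \ref{generic} lie on straight segments, and no $Y_i$ contains $0$. So for large $s$, the rotator component of every intermediate class has norm at least $\min(s_i,s_{i+1})-1$.

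Theorem \ref{orbit} now gives an orbit that visits the $U_i$ in order. If $|\kappa_i|\to\infty$, then $s_i\to\infty$ because $s_i\ge|c_i|$, and the orbit escapes by \eqref{fast}. \hfill$\Box$

\medskip
\noindent\emph{Proof of Corollary \ref{cor}.}
Choose $(\omega_i)_{i\ge0}$ so that every tail is dense in $\Omega$, and let $s_i\to\infty$ fast enough. If $H^1(N,\R)\ne0$, let also $|c_i|\to\infty$. By Lemma \ref{apriori}, on $\tilde{\mathcal M}(\kappa_i)$ we have $\dot\theta=s_i\omega_i+O(1)$. If $|c_i|\to\infty$, the maximum of $|\dot x|$ over any unit time interval of an orbit in this set tends to infinity. Apply Theorem \ref{main} with sufficiently small neighborhoods $U_i$. \hfill$\Box$

\begin{thebibliography}{MVV}
\bibitem[Ar]{Ar} V. I. Arnold, Instability of dynamical systems with several degrees of freedom, {\it Soviet Math. Dokl.} {\bf 5} (1964), 581--585.
\bibitem[Be]{Be} P. Bernard, The dynamics of pseudographs in convex Hamiltonian systems, {\it J. Amer. Math. Soc.} {\bf 21} (2008), 615--669.
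\bibitem[BC]{BC} P. Bernard and G. Contreras, A generic property of families of Lagrangian systems, {\it Ann. of Math.} {\bf 167} (2008), 1099--1108.
\bibitem[BKZ]{BKZ} P. Bernard, V. Kaloshin and K. Zhang, Arnold diffusion in arbitrary degrees of freedom and normally hyperbolic invariant cylinders, {\it Acta Math.} {\bf 217} (2016), 1--79.
\bibitem[Bs]{Bs} U. Bessi, An approach to Arnold's diffusion through the calculus of variations, {\it Nonlinear Anal.} {\bf 26} (1996), 1115--1135.
\bibitem[BT]{BT} S. Bolotin and D. Treschev, Unbounded growth of energy in nonautonomous Hamiltonian systems, {\it Nonlinearity} {\bf 12} (1999), 365--388.
\bibitem[C]{C} C.-Q. Cheng, Arnold diffusion in nearly integrable Hamiltonian systems, arXiv:1207.4016.
\bibitem[CX]{CX} C.-Q. Cheng and J. Xue, Arnold diffusion in nearly integrable Hamiltonian systems of arbitrary degrees of freedom, arXiv:1503.04153.
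\bibitem[CY]{CY} C.-Q. Cheng and J. Yan, Existence of diffusion orbits in a priori unstable Hamiltonian systems, {\it J. Differential Geom.} {\bf 67} (2004), 457--517.
\bibitem[DLS]{DLS} A. Delshams, R. de la Llave and T. M. Seara, A geometric approach to the existence of orbits with unbounded energy in generic periodic perturbations by a potential of generic geodesic flows of $\T^2$, {\it Comm. Math. Phys.} {\bf 209} (2000), 353--392.
\bibitem[Du]{Du} J. Du, Generic linear momentum escape for twist maps, arXiv:2611.00254.
\bibitem[GT]{GT} V. Gelfreich and D. Turaev, Unbounded energy growth in Hamiltonian systems with a slowly varying parameter, {\it Comm. Math. Phys.} {\bf 283} (2008), 769--794.
\bibitem[Gu]{Gu} A. Gulkanov, The Arnold diffusion conjecture for generic analytic Hamiltonian systems with three or more degrees of freedom, arXiv:2612.36634.
\bibitem[KZ]{KZ} V. Kaloshin and K. Zhang, {\it Arnold Diffusion for Smooth Systems of Two and a Half Degrees of Freedom}, Ann. of Math. Studies 208, Princeton University Press, 2020.
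\bibitem[Me]{Me} R. Ma\~n\'e, Generic properties and problems of minimizing measures of Lagrangian systems, {\it Nonlinearity} {\bf 9} (1996), 273--310.
\bibitem[Ma1]{Ma1} J. N. Mather, Action minimizing invariant measures for positive definite Lagrangian systems, {\it Math. Z.} {\bf 207} (1991), 169--207.
\bibitem[Ma2]{Ma2} J. N. Mather, Variational construction of connecting orbits, {\it Ann. Inst. Fourier} {\bf 43} (1993), 1349--1386.
\bibitem[MVV]{MVV} K. Mulmuley, U. Vazirani and V. Vazirani, Matching is as easy as matrix inversion, {\it Combinatorica} {\bf 7} (1987), 105--113.
\bibitem[Tr]{Tr} D. Treschev, Evolution of slow variables in a priori unstable Hamiltonian systems, {\it Nonlinearity} {\bf 17} (2004), 1803--1841.
\end{thebibliography}
\end{document}
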